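# Pencils of curves with few singular fibers: a symplectic Belyi theorem

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $f:S\to\mathbb P^1$ be a relatively minimal non-isotrivial fibration of genus $g\ge2$ on a complex projective surface, with $s$ singular fibers. The canonical class inequalities state that $K_f^2\le(2g-2)(s-2)$ if $f$ is semistable [Vo], and $K_f^2\le(2g-2)(3s-2)$ in general [Ta1, Theorem D]. A question going back to Szpiro asks how small $s$ can be.

Beauville [Be] proved that $s\ge3$. In the semistable case, Tan [Ta2] proved that $s\ge5$. This bound rises to $6$ if $S$ is not ruled [TTZ], and to $7$ if $S$ is of general type [LTZ]. A count of moduli gives much larger bounds on generic surfaces (Proposition 4.1). This leaves the following problem.

*Can the topology of the surface, or of the pencil, force the number of singular fibers to be large?*

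By Donaldson's theorem [Do], the problem makes sense on symplectic 4-manifolds. Szpiro-type inequalities were considered in this setting in [ABKP]. We show that the answer is no. Eleven semistable fibers always suffice, and three suffice if arbitrary fibers are allowed.

**Definition I.** A *pencil* on a closed connected oriented 4-manifold $X$ is a smooth map $\phi:X\setminus B\to\mathbb P^1$, with $B$ finite, satisfying two conditions.

1. The base points and critical points have a neighborhood with a complex structure, inducing the orientation, in which $\phi$ is meromorphic and nowhere locally constant.
2. The map $S\to\mathbb P^1$ obtained by resolving the base points has connected fibers.

The *singular fibers* are the fibers of $S\to\mathbb P^1$ that contain a critical point. The pencil is *Lefschetz* if its local forms at base points and critical points are $v/u$ and $c+uv$. A fiber of a Lefschetz pencil may contain several nodes.

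**Definition II.** A pencil on $(X,\omega)$ is *symplectic* if $\omega$ tames the above complex structure and is positive on the fibers at all non-critical points.

The main results are the following.

**Theorem A.** *Every closed symplectic 4-manifold $(X,\omega)$ with $[\omega]$ rational has a symplectic Lefschetz pencil with at most eleven singular fibers.*

**Theorem B.** *Every such manifold has a symplectic pencil with no singular fibers except over $0,1,\infty$. If $\chi_{\rm top}(X)+\operatorname{sign}(X)>4$, then no pencil on $X$ has fewer than three singular fibers.*

Theorem B is an analogue of Belyi's theorem [Bel], and shows that Beauville's bound is attained symplectically on every surface with $\chi(\mathcal O)\ge2$. The connectedness of the fibers is essential. Without it, one can compose a pencil with a Belyi function, as González-Diez [GD] does for surfaces over number fields.

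Any symplectic form can be made rational by a small perturbation. Gompf's realization theorem [Go] therefore gives:

**Corollary.** *Every finitely presented group is the fundamental group of a symplectic Lefschetz fibration over $S^2$ with at most eleven singular fibers.*

The construction also describes the monodromy of ordinary algebraic pencils.

**Theorem C.** *Let $L$ be a very ample line bundle on a smooth complex projective surface. For all large $d$, a general pencil in $|dL|$ has a distinguished system of vanishing cycles consisting of at most eleven consecutive blocks of pairwise disjoint curves. Thus its monodromy factorization is Hurwitz equivalent to a product of eleven positive multitwists.*

Our pencils are pulled back from the plane. This device appears in the degree doubling constructions of Smith [Sm] and Auroux–Katzarkov [AK]; see also [Au]. The Morsification of $\xi^d-z^d$ by Chebyshev polynomials is classical [AC, GZ]. The new point is that the map to the plane needs to be a branched covering only near *two* fibers of a given pencil. Near these fibers its branch locus can be prescribed freely.

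We do not determine the best constant in Theorem A. Nor do we prove an algebraic version of Theorem B over number fields.

**Notations.** A real linear map $\lambda:T_pX\to\mathbb C$ is *positive* if $\omega\wedge i\lambda\wedge\bar\lambda>0$. This means that $\lambda$ is onto and $\omega$ is positive on its oriented kernel. A map to $\mathbb P^1$ is positive at $p$ if its differential is. Positivity is an open condition, and it is preserved by orientation-preserving local diffeomorphisms of the target. Norms refer to a fixed Riemannian metric, and $\mu_d$ is the group of $d$-th roots of unity.

## 1 Preliminaries and technical lemmas

### 1.1 Moving the critical values

We use Donaldson's theorem [Do] in the following form. *If $[\omega]$ is integral, then for all large $k$ there is a symplectic Lefschetz pencil on $X$ whose fibers are Poincaré dual to $k[\omega]$.* Such a pencil has $k^2[\omega]^2$ base points.

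**Lemma 1.1.** *Let $J$ be an almost complex structure tamed by $\omega$ on a compact set. There is $\tau_0>0$ such that, on this set, any map $\phi$ is positive wherever*
$$\partial\phi\ne0,\qquad |\bar\partial\phi|\le\tau_0|\partial\phi|.$$

*Proof.* A nonzero $J$-linear map is positive, because its kernel is a complex line. The $J$-linear maps of norm one form a compact set, and positivity is an open condition. **Q.E.D.**

**Lemma 1.2.** *Let $f$ be a symplectic Lefschetz pencil with critical values $a_1,\dots,a_r$, and let $b_1,\dots,b_r$ be distinct points of $\mathbb P^1$. Then $f$ can be deformed, through symplectic Lefschetz pencils with the same base points, to one with critical values $b_1,\dots,b_r$.*

*Proof.* Choose an isotopy $\psi_t$ of $\mathbb P^1$, holomorphic near each $a_i$, with $\psi_0=\mathrm{id}$ and $\psi_1(a_i)=b_i$. Take disjoint coordinate balls around the base points, on which $f=v/u$. Outside these balls put $f_t=\psi_t\circ f$. Inside them put
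$$f_t(p)=\psi_{t\theta(\log|p|)}(f(p)),\qquad p=(u,v),$$
where $\theta$ increases from $0$ near the center to $1$ near the boundary. The range of $\log|p|$ is infinite, so $\sup|\theta'|$ can be made arbitrarily small.

On the balls, $|df|\asymp1/|p|$, and
$$(d\psi_{t\theta})^{-1}df_t=df+O\big(\sup|\theta'|/|p|\big).$$
Hence $f_t$ is positive there by Lemma 1.1. The local forms at the base points and critical points are unchanged. **Q.E.D.**

If $0$ and $\infty$ are not among the $a_i,b_i$, we may take $\psi_t$ to be the identity near $0$ and $\infty$.

### 1.2 The third section

Let $f$ be a Lefschetz pencil of genus $g$ with $n$ base points, and suppose that $0,\infty$ are regular values. The bundle $f^*\mathcal O(1)$ extends to a line bundle $L$ on $X$. We have $f=s_1/s_0$ for smooth sections of $L$, with $(s_0,s_1)=(u,v)$ in a trivialization near each base point. Put
$$C_0=\{s_1=0\},\qquad C_\infty=\{s_0=0\}.$$
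For another smooth section $w$, write
$$\pi=(s_0:s_1:w):X\to\mathbb P^2,\qquad x=s_1/s_0,\qquad z=w/s_0 .$$

**Definition 1.3.** Let $A_0,A_\infty\subset\mathbb C$ be finite sets. The section $w$ is *adapted to* $(A_0,A_\infty)$ if there are $0<\rho<1$, a union $D$ of coordinate balls around the base points, and a complex structure near the closure of
$$U=D\cup\{|x|<\rho\}\cup\{|x|>1/\rho\},$$
with the following properties.

1. The map $\pi$ is holomorphic near $\overline U$ and equals $(u:v:1)$ on $D$.
2. Near $\overline U$, the map $\pi$ is locally biholomorphic except along finitely many disjoint discs $\{\eta=0\}$ of two kinds. A disc of the first kind lies over $|x|\le\rho$, and near it there are holomorphic coordinates $(x,\eta)$ with
$$w/s_0=a+\eta^2,\qquad a\in A_0 .$$
A disc of the second kind lies over $|x|\ge1/\rho$, and near it there are holomorphic coordinates $(1/x,\eta)$ with
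$$w/s_1=a+\eta^2,\qquad a\in A_\infty .$$
3. The section $w$ vanishes on a union $V$ of coordinate balls around the critical points of $f$, and $\overline V\cap\overline U=\emptyset$.

We put $Y=X\setminus(U\cup V)$. On this compact set, $x$ and $z$ are smooth, $x\ne0$, and $x$ is a submersion. If $f$ is symplectic, then $x$ is positive on $Y$.

**Lemma 1.4.** *Suppose that $f$ is symplectic and $n\ge2$. For any sets $A_0,A_\infty\subset\mathbb C$ of $2n+2g-2$ points each, there is an adapted section whose complex structure is tamed by $\omega$.*

*Proof.* By Riemann's existence theorem, there is a connected simple covering $h:C\to\mathbb P^1$ of degree $n$ and genus $g$, branched exactly over $A_0$. For its monodromy, take $(12)$ repeated $2g+2$ times, followed by each of $(13),\dots,(1n)$ twice.

The function $1/h$ is a local coordinate at each of the $n$ poles. We can therefore identify $C_0$ with $C$, by an orientation-preserving diffeomorphism, so that $h=1/u$ near the base points. This gives $C_0$ a complex structure.

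At a point of $C_0\setminus B$, a complement $H$ to $TC_0$ determines a complex structure $J_H$ on $TX=TC_0\oplus H$, for which $dx$ is complex linear. The complements form an affine space, and $J_H$ depends affinely on $H$. Thus the complements for which $J_H$ is tame form a convex set. This set contains the $\omega$-orthogonal complement. Near a base point it also contains $\ker du$, which gives the original complex structure.

By a partition of unity, we obtain a connection for $x$ near $C_0\setminus B$ which equals $\ker du$ near the base points and makes $J_H$ tame along $C_0$. Radial parallel transport gives a trivialization
$$\{|x|<2\rho\}\cong(C_0\setminus B)\times\Delta_{2\rho}.$$
The product complex structure is the original one near the base points, and it is tame for small $\rho$.

On this product, define $w=s_0h$. Near a base point this gives $w=u\cdot(1/u)=1$. The ramification points of $h$ give the discs of the first kind.

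Do the same near $C_\infty$, with the roles of $s_0$ and $s_1$ exchanged. Set $w=1$ on sufficiently small balls around the base points. These definitions agree on overlaps. Finally, extend $w$ to $X$ by a cutoff outside a small neighborhood of $\overline U$. **Q.E.D.**

For any adapted section there is a constant $c$ such that
$$|\alpha\,dx|+|\beta\,dz|\le c\,|\alpha\,dx+\beta\,dz|\qquad\text{on }\{|x|\le\rho\},\quad\alpha,\beta\in\mathbb C.\tag{1}$$
Indeed, away from the discs, $dx$ and $dz$ are independent. Near a disc, $dz$ is a multiple of $d\eta$. On $D$, the forms $dx$ and $dz$ are multiples of $dv-x\,du$ and $du$, which are uniformly independent. So (1) follows by compactness.

## 2 Pencils with eleven semistable fibers

### 2.1 A modification of the Fermat pencil

Fix $d\ge3$, and define the Chebyshev polynomial $T$ by $T(t+t^{-1})=t^d+t^{-d}$. Its critical points are simple, its critical values are $\pm2$, and $T(t)-t^d$ has degree $d-2$.

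Let $P_R=\{|\xi|\le R,\ |z|\le R\}$. Fix a smooth function $\chi:\mathbb C\to[0,1]$, equal to $1$ near the closed unit disc and supported in $|t|<2$. For $F$ holomorphic near $P_{3R}$ and $0\le t\le1$, put
$$G_t=F+t\,\chi(\xi/R)\chi(z/R)\big(T(\xi)-T(z)-F\big).\tag{2}$$

**Lemma 2.1.** *Let $\tau>0$. For all sufficiently large $R$, if $|F-(\xi^d-z^d)|\le1$ on $P_{3R}$, then each $G=G_t$ satisfies, on $P_{2R}$,*
$$G_{\bar\xi}=0\ \text{ if }|\xi|\le R,\qquad |G_{\bar\xi}|<\tau|G_\xi|\ \text{ if }|\xi|\ge R.$$
*The same statements hold for the variable $z$.*

*Proof.* The first assertion is immediate from (2). By Cauchy's estimates, all first derivatives of $G-(\xi^d-z^d)$ are $O(R^{d-3})$ on $P_{2R}$. The $\xi$-derivative of $\xi^d$ has modulus at least $R^{d-1}$ when $|\xi|\ge R$. The second assertion follows. **Q.E.D.**

For $\epsilon>0$, consider the Fermat pencil on $\mathbb P^2$:
$$\Phi=\frac{s_1^d-\epsilon^dw^d}{s_0^d-\epsilon^dw^d}.$$
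It has $d^2$ simple base points. Its only critical points are the three coordinate points. We use the following charts around them.

| point | coordinates $(\xi,z)$ | local function |
|---|---|---|
| $(1:0:0)$ | $(s_1/\epsilon s_0,\ w/s_0)$ | $\Phi$ |
| $(0:1:0)$ | $(s_0/\epsilon s_1,\ w/s_1)$ | $1/\Phi$ |
| $(0:0:1)$ | $(s_1/\epsilon^2w,\ s_0/\epsilon^2w)$ | $1-\Phi$ |

In all three charts the local function equals $\epsilon^dF$, where
$$F=\frac{\xi^d-z^d}{1-\epsilon^dz^d}.$$

For fixed $R$ and small $\epsilon$, this $F$ satisfies the hypothesis of Lemma 2.1. Moreover, the three copies $Q_0,Q_\infty,Q_1$ of $P_{2R}$ are disjoint and contain no base point. Let $\Phi_t$ be obtained from $\Phi$ by replacing $F$ with $G_t$ in all three charts.

### 2.2 Proof of Theorem A

By Donaldson's theorem, it suffices to prove the following.

**Theorem 2.2.** *Let $f$ be a symplectic Lefschetz pencil of genus $g$, with $n\ge2$ base points and $r$ singular fibers. For every*
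$$d\ge\max\{3,\ r,\ 2n+2g-2\},\tag{3}$$
*there is a symplectic Lefschetz pencil with at most eleven singular fibers, whose fiber class is $d$ times that of $f$.*

*Proof.* By Lemma 1.2, we may assume that the critical values of $f$ lie in $\mu_d$. The set $T^{-1}(6)$ consists of $d$ non-critical points of $T$. By Lemma 1.4, choose $w$ adapted to sets $A_0,A_\infty\subset T^{-1}(6)$.

Let $\tau_0$ be the constant of Lemma 1.1 for $\overline U$. Enlarge $c$ so that (1) holds also for the pair $d(1/x),\,d(w/s_1)$ on $\{|x|\ge1/\rho\}$, and for the pair $du,\,dv$ on $D$. Choose $R$ as in Lemma 2.1 with $\tau=\tau_0/c$, and larger than $|a|$ for all $a\in T^{-1}(6)$. Finally choose $\epsilon$ small, and put
$$\phi=\Phi_1\circ\pi .$$

For small $\epsilon$ we have
$$\pi^{-1}(Q_0)\subset\{|x|<\rho\},\qquad\pi^{-1}(Q_\infty)\subset\{|x|>1/\rho\},\qquad\pi^{-1}(Q_1)\subset D.$$
The base points of $\Phi$ tend to $(0:0:1)$. Their inverse images therefore lie in $D$, and they are $nd^2$ simple base points of $\phi$. We examine $\phi$ on five regions.

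(i) *On $Y$.* As $\epsilon\to0$, the map $\phi$ tends to $x^d$ in $C^1$. Hence it is positive.

(ii) *On $V$.* Here $\phi=f^d$. Its critical points are those of $f$. They are nondegenerate and have value $1$.

(iii) *On $U$, outside the inverse images of the $Q_j$.* Here $\phi=\Phi\circ\pi$ is meromorphic, and a critical point would have to lie on a ramification disc. On a disc of the first kind,
$$\phi=\frac{x^d-\epsilon^da^d}{1-\epsilon^da^d}.$$
Its derivative vanishes only at $x=0$, and that point lies over $Q_0$. Discs of the second kind are treated symmetrically. So there are no critical points in this region, and $\phi$ is positive.

(iv) *Over the shells $P_{2R}\setminus P_R$.* The functions $\xi,z$ pull back to holomorphic functions on $X$. By Lemma 2.1 and (1), the pullback of $G=G_1$ satisfies
$$|\bar\partial G|\le\tau\big(|G_\xi\,d\xi|+|G_z\,dz|\big)\le c\tau|\partial G|=\tau_0|\partial G|.$$
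The constant $c$ does not depend on $\epsilon$, since (1) holds for arbitrary $\alpha,\beta$.

The middle term is nonzero. Indeed, either $|\xi|\ge R$ and $G_\xi\,d\xi\ne0$, or $|z|\ge R$ and $G_z\,dz\ne0$. In the second case we use that $R>|a|$ for all branch values $a$. Thus $\phi$ is positive by Lemma 1.1.

(v) *Over the inner polydiscs $P_R$.* The local function is
$$\epsilon^d\big(T(\xi)-T(z)\big).$$
Where $\pi$ is unramified, its critical points are nondegenerate, with values in $\epsilon^d\{4,0,-4\}$. Near a ramification disc it becomes
$$\epsilon^d\big(T(\xi)-T(a+\eta^2)\big),\qquad T(a)=6,\quad T'(a)\ne0.$$
The critical points on the disc are again nondegenerate, with values in $\epsilon^d\{-4,-8\}$. No ramification disc lies over $Q_1$.

Consequently, all critical values of $\phi$ lie in
$$\Lambda\ \cup\ \Lambda^{-1}\ \cup\ \{1,\ 1\pm4\epsilon^d\},\qquad\Lambda=\epsilon^d\{4,0,-4,-8\}.$$
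This set has eleven elements.

The Milnor fiber of a node is connected. After blowing up the base points, the connected components of the fibers therefore form a connected unramified covering of $\mathbb P^1$. So the fibers are connected. Finally, $\phi$ is homotopic to $\Phi\circ\pi$ relative to a neighborhood of its base points, so the fiber class is dual to $d\,c_1(L)$. **Q.E.D.**

*Remark.* Put $\ell=2n+2g-2$. The construction has $3n(d-1)^2+2\ell(d-1)+r'$ nodes, where $r'$ is the number of nodes of $f$. Since $\ell=3n+K_XL$ and $r'=3n+2K_XL+\chi_{\rm top}(X)$, this equals $3d^2n+2d\,K_XL+\chi_{\rm top}(X)$. This is the number required by the Euler characteristic formula.

## 3 Pencils with three singular fibers

### 3.1 Proof of the existence part of Theorem B

Start with a symplectic Lefschetz pencil $f$ with $n\ge2$, and put $e=2n+2g-2\ge2$. By Lemma 1.2, we may assume that every critical value $b$ of $f$ satisfies
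$$b^e\in2\pi i\,\mathbb Z\setminus\{0\}.$$
By Lemma 1.4, choose $w$ adapted to
$$A_0\subset2\pi i\,\mathbb Z,\qquad A_\infty=\mu_e .$$
Since $x^e$ is positive on the compact set $Y$, there is an integer $M\ge1$ such that $Mx^e+z$ is positive on $Y$.

For a large integer $m$, put $N=Mm^e+1$ and
$$\phi_m=\Big(1-\frac{x^e}{m^e}\Big)^N\Big(1-\frac zm\Big)^m.\tag{4}$$
On compact subsets of $X\setminus C_\infty$, these maps converge in $C^1$ to
$$\phi_\infty=\exp(-Mx^e-z).$$
For large $m$, the map $\phi_m$ is therefore positive on $Y$. It is meromorphic on $U\cup V$, and all its zeros and poles lie in $U$.

*Step 1: the critical points with values in $\mathbb C^*$.* On $V$ we have $z=0$. The critical points there are those of $f$, and their values tend to $\exp(-Mb^e)=1$.

On $U$, the $z$-derivative of (4) is nonzero wherever $\phi_m\in\mathbb C^*$. So the critical points in question lie on the ramification discs.

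A disc of the first kind contains exactly one, namely $x=\eta=0$. Its value is $(1-a/m)^m$, which tends to $\exp(-a)=1$.

On a disc of the second kind we have $z=ax$, with $a^e=1$ and $|x|>1$. Put $t=ax/m$. Then $\phi_m=(1-t^e)^N(1-t)^m$ on the disc, and
$$\frac d{dt}\log\phi_m=-\frac{Ne\,t^{e-1}+m(1+t+\dots+t^{e-1})}{1-t^e}.$$
Since $|t|>1/m$,
$$m\,|1+t+\dots+t^{e-1}|\le e\,m^e|t|^{e-1}<Ne\,|t|^{e-1}.$$
So such a disc contains no critical point with value in $\mathbb C^*$.

We have found a finite set $\Sigma$ of critical points, independent of $m$. Each of them is an isolated critical point of $\phi_\infty$ with value $1$.

*Step 2: making the critical values equal.* For $p\in\Sigma$, fix a cutoff $\chi_p$ equal to $1$ near $p$. Take it supported in a small ball on which $\phi_\infty$ is holomorphic with no other critical point. Put
$$\phi=\phi_m+\sum_{p\in\Sigma}\big(1-\phi_m(p)\big)\chi_p .$$
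As $m\to\infty$, this map tends to $\phi_\infty$ in $C^1$ on the balls. Hence, for large $m$, it has no zeros on them and is positive on the supports of the $d\chi_p$. Elsewhere it differs locally from $\phi_m$ by a constant. Thus $1$ is the only critical value of $\phi$ in $\mathbb C^*$.

*Step 3: the base points.* As a rational function on $\mathbb P^2$, (4) is indeterminate only at $(0:0:1)$ and $(0:1:0)$. The map $\pi$ is locally biholomorphic over both points, since $0\notin A_\infty$.

Blow up the base points of $f$. Each remaining point of indeterminacy is a transverse intersection of a zero curve and a pole curve. There $\phi=\xi^j/\eta^k$ in suitable coordinates.

Such a point is resolved by toric blow-ups. Wherever $\phi$ takes a value in $\mathbb C^*$ on the resolution, it is a nonzero power of a nonvanishing toric coordinate. So no new critical value appears in $\mathbb C^*$, and the resolved map $S\to\mathbb P^1$ is a submersion outside the fibers over $0,1,\infty$.

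*Step 4: connectedness.* Let $S^*\subset S$ be the inverse image of $\mathbb C^*$. It is connected. The critical points in $S^*$ are isolated plane curve singularities, so their Milnor fibers are connected. The components of the fibers of $S^*\to\mathbb C^*$ therefore form a finite connected unramified covering of $\mathbb C^*$, of some degree $k$.

It follows that $\phi$ has a continuous $k$-th root on $S^*$. But $\phi$ vanishes to order $N$ along $\{x=m\}$, and to order $m$ along $\{z=m\}$. Since $N$ and $m$ are coprime, $k=1$. The fibers over $0$ and $\infty$ are then connected as well, because $S\to\mathbb P^1$ is open and proper. **Q.E.D.**

### 3.2 Two singular fibers do not suffice

The following completes the proof of Theorem B.

**Proposition 3.1.** *If $X$ has a pencil with at most two singular fibers, then*
$$\chi_{\rm top}(X)+\operatorname{sign}(X)\le4.$$

*Proof.* The left side is unchanged by blowing up. We may therefore work on the fibered manifold $S$, and assume that all fibers are smooth except possibly $F_0$ and $F_\infty$. Cut $S$ along the inverse image of the unit circle. The two pieces retract onto $F_0$ and $F_\infty$.

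Let $l_j$ be the number of irreducible components of $F_j$. Distinct components intersect nonnegatively, $F_j$ is connected, and the fiber class has intersection zero with each component. By Zariski's lemma, the corresponding piece has signature $1-l_j$. Novikov additivity gives
$$\operatorname{sign}(S)=2-l_0-l_\infty .$$
On the other hand,
$$\chi_{\rm top}(S)=\chi_{\rm top}(F_0)+\chi_{\rm top}(F_\infty)\le2+l_0+l_\infty .$$
Adding these proves the claim. **Q.E.D.**

## 4 Applications to algebraic surfaces

### 4.1 Proof of Theorem C

Choose general holomorphic sections $s_0,s_1,w$ of $L$. Then $f=s_1/s_0$ is a Lefschetz pencil with $0,\infty$ as regular values. Fix $d$ satisfying (3).

For small $\rho$, the map $\pi$ is simply branched over $|x|<2\rho$ along $2n+2g-2$ disjoint holomorphic graphs $z=a_i(x)$. The corresponding statement holds near $x=\infty$. We deform $\pi$ in three steps.

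1. Use Lemma 1.2, with $\psi_t$ the identity near $0$ and $\infty$, to move the critical values of $f$ into $\mu_d$. Replace $s_1$ by $f_ts_0$. After shrinking $\rho$, this changes nothing over $|x|<2\rho$ or $|x|>1/(2\rho)$, or near the base points.

2. Join the graphs $a_i(x)$ to distinct constants in $T^{-1}(6)$ through disjoint holomorphic graphs $a_{i,t}(x)$. To do so, first replace $a_i(x)$ by $a_i((1-t)x)$, and then move the constants. Choose a smooth family $\Psi_{t,x}$ of compactly supported diffeomorphisms of $\mathbb C$, starting at the identity, which equals translation by $a_{i,t}(x)-a_i(x)$ near $a_i(x)$. Change $w$ by replacing $z$ with $\Psi_{t\chi(x/\rho),x}(z)$. Do the same near $x=\infty$.

3. Multiply $w$ by $1-t\chi_V$, where $\chi_V$ is a cutoff equal to $1$ near the critical points of $f$.

We obtain a path of maps $\pi_t$. Each is holomorphic on a fixed set $U\cup V$, for a continuously varying complex structure. In step 2 this structure is pulled back from $\mathbb P^2$ away from the ramification discs, and is the original one near these discs and near the base points. At the end of the path, $w$ is adapted to subsets of $T^{-1}(6)$.

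We do not need tameness here. The proof of Theorem 2.2, with "submersive" in place of "positive", shows that $\Phi_1\circ\pi_1$ is a Lefschetz pencil with at most eleven singular fibers.

For small $\epsilon$, consider the path $\Phi\circ\pi_t$, followed by the path $\Phi_t\circ\pi_1$. It joins an algebraic pencil in $|dL|$ to $\Phi_1\circ\pi_1$. All its members have $nd^2$ simple base points, and all their critical points are isolated and holomorphic:

- On $Y$ and $V$, the maps are close to $x^d$.
- On $U$, along the first path, critical points lie over the coordinate points or on the ramification discs. On these discs $\Phi\circ\pi_t$ is nonconstant.
- Along the second path, Lemma 2.1 excludes critical points over the shells. The critical set over each inner polydisc is then a compact analytic set, finite over a polydisc, and hence finite.

Each member can be Morsified by small holomorphic perturbations near its critical points, extended by cutoffs. The isotopy class of the result is independent of the choices and locally constant along the path. Indeed, among small holomorphic perturbations of finitely many isolated singularities, those that are Morse with distinct critical values form the complement of a hypersurface, which is connected.

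At the beginning of the path, a nearby general algebraic pencil in $|dL|$ is such a Morsification. All general pencils in $|dL|$ are isotopic. At the end of the path, Morsification only separates the critical values of the nodes in each of the eleven fibers. Nodes in the same fiber have disjoint vanishing cycles, and these give the required blocks. **Q.E.D.**

### 4.2 Comparison with algebraic pencils

The collisions of singular fibers in Theorem C cannot in general be realized algebraically on the given surface. This is a standard consequence of the Parshin–Arakelov finiteness theorem.

**Proposition 4.1.** *Let $X\subset\mathbb P^3$ be a surface of degree $m\ge5$ whose coefficients are algebraically independent over $\mathbb Q$. Every non-isotrivial algebraic pencil on $X$ has at least $\binom{m+3}3-13$ singular fibers.*

*Proof.* The fibers have genus at least $2$, and $s\ge3$ by [Be]. Normalize three critical values to $0,1,\infty$, and let $k$ be the field generated by the others.

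By [Ar], there are only finitely many non-isotrivial families of a given genus that are smooth outside this set. Hence the conjugates of $X$ under $\operatorname{Aut}(\mathbb C/k)$ fall into finitely many birational classes. Smooth birational surfaces of degree $m\ge5$ are projectively equivalent, so the moduli point of $X$ is algebraic over $k$.

This point has transcendence degree $\binom{m+3}3-16$, while $k$ has transcendence degree at most $s-3$. **Q.E.D.**

Thus the least number of singular fibers is unbounded for algebraic pencils, while it is universally bounded on the underlying symplectic manifolds.
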